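\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newcommand{\PGL}{{\rm PGL}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\End}{{\rm End}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fsl}{\mathfrak{sl}}

\newtheorem{main}{Theorem}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
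\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Discrete subgroups of $\PGL_3$ over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue for $\PGL_3$ of Ihara's theorem on discrete subgroups of $\PGL_2$ over a $p$-adic field. A finitely generated discrete subgroup of $\PGL_3(\Q_p)$ either acts minimally on the flag variety or is virtually a free product of groups $F_n\times\Z$, and all these free products occur with a non-minimal action. We also show that, for every $p$-adic field $k$, the discrete faithful representations of a closed surface group of genus at least two into $\SL_3(k)$ form a nowhere dense set. The proofs use closed straight galleries in the Bruhat--Tits building.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a finite extension of $\Q_p$, with valuation ring $\oo$ and uniformizer $\pi$. Write $F_n$ for the free group of rank $n\ge 0$, so that $F_0\times \Z=\Z$ and $F_1\times\Z=\Z^2$. The group $\PGL_3(k)$ acts on its building $X$, on the projective plane $\PP^2(k)$, and on the variety $\mathcal F(k)$ of flags in this plane. An action is \emph{minimal} if all its orbits are dense. A subgroup which does not act minimally on $\mathcal F(k)$ is the analogue of a Kleinian group of the second kind, that is, of one whose limit set is not the whole sphere.

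Ihara \cite{Ih} proved that every torsion-free discrete subgroup of $\PGL_2(k)$ is free. For $\PGL_3(k)$ the classical examples of discrete subgroups are lattices over subfields, Schottky groups, and products $F_n\times\Z$ inside a Levi subgroup. Douba, Kubrak and Tsouvalas \cite{DKT} recently added $\Z^2*\Z$ to the list, by playing ping-pong in $\PP^2(k)$. This raises the problem of finding all groups of the second kind, and in particular of deciding whether a closed surface group is one of them. We solve this problem over $\Q_p$ by means of the following structure theorem.

\begin{main}\label{structure}
Let $\G$ be a finitely generated torsion-free discrete subgroup of $\PGL_3(k)$. Then $\G$ is a free product of finitely many subgroups $H$, each of which satisfies one of the following.
\begin{enumerate}
\item $H$ has a subgroup of finite index isomorphic to $F_n\times \Z$ for some $n\ge0$.
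\item There is a field $K$ with $\Q_p\subseteq K\subseteq k$ such that a conjugate of $H$ lies in $\PGL_3(K)$ and acts minimally on $\mathcal F(K)$.
\end{enumerate}
\end{main}

For $k=\Q_p$ there are no proper intermediate fields, and the result is a classification.

\begin{main}\label{classification}
For a finitely generated group $\G$ the following are equivalent.
\begin{enumerate}
\item A subgroup of finite index in $\G$ is isomorphic to a discrete subgroup of $\PGL_3(\Q_p)$ which does not act minimally on $\mathcal F(\Q_p)$.
\item A subgroup of finite index in $\G$ embeds in $\PGL_3(\Q_p)$ in such a way that some nonempty open subset of $\PP^2(\Q_p)$ is disjoint from its images under all nontrivial elements.
\item A subgroup of finite index in $\G$ is isomorphic to $(F_{n_1}\times\Z)*\cdots*(F_{n_r}\times\Z)$ for some $r\ge 0$ and $n_i\ge0$.
\end{enumerate}
\end{main}

\begin{maincor}
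Let $\G$ be a finitely generated discrete subgroup of $\PGL_3(\Q_p)$ which does not act minimally on $\mathcal F(\Q_p)$. Then every finitely generated subgroup of $\G$ is finitely presented. If $\G$ does not contain $\Z^2$, it is virtually free. If $\G$ has property $(T)$, it is finite.
\end{maincor}

\noindent This is read off from condition (3), since condition (1) passes to subgroups.

Over $\mathbb R$, the discrete faithful representations of a closed surface group into $\SL_3$ include an open set, the Hitchin component \cite{CG}. Over $k$, Tsouvalas \cite{Ts1} found open sets of quasi-isometric embeddings of free groups into $\SL_3(k)$ which are not Anosov. So the absence of Anosov surface groups over $k$ does not by itself rule out an open set for surface groups. The next theorem does.

\begin{main}\label{surface}
Let $S$ be the fundamental group of a closed orientable surface of genus $g\ge2$. The injective representations with discrete image form a closed nowhere dense subset of $\Hom(S,\SL_3(k))$.
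\end{main}

\noindent This follows from an instability statement for general freely indecomposable groups, Theorem \ref{instability}. We do not decide whether a group as in Theorem \ref{structure}(2) must be a lattice in $\PGL_3(K)$, nor whether $S$ has any discrete embedding in $\SL_3(k)$. What we prove is that such an embedding would act minimally on the flags over a subfield, and could not be stable under perturbation.

The proofs go as follows. A freely indecomposable non-cyclic group $H$ preserves a connected set of chambers of $X$ which is finite modulo $H$ and has no free edge (\S3). This set is covered by periodic straight galleries. The powers of the period of such a gallery converge to a projector $E$ of rank two. The closure of $H$ in the matrix algebra contains a group $G_E$ acting on the image of $E$, and we show in \S4 that $G_E$ is both unbounded and open modulo scalars when $H$ is Zariski dense over $\Q_p$. Hence $G_E$ contains $\SL_2(k)$. Minimality is deduced from this in \S5, and instability in \S6.

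\begin{remark}
The closest earlier result that we know is due to Dey and Hurtado \cite{DH}, who gave criteria for a discrete subgroup of $\SL_3(\mathbb R)$ to have full limit set. Theorem \ref{classification} has no real analogue, as Fuchsian surface groups show. The examples in \S5.3 adapt the ping-pong argument of \cite{DKT} from $\Z^2$ to $F_2\times\Z$; for free products in higher dimension see \cite{Ts2}. Pointed chambers, straight galleries and their description by lattices are taken from Kang and Li \cite{KL1,KL2}. Studying a linear group through its closure in the matrix algebra is a classical method; see \cite{GM}. The idea of creating a relation by perturbing a non-discrete group, used in \S6, goes back to Glutsyuk \cite{Gl}, and related instability results for free subgroups of $\SL_3(\mathbb R)$ are in \cite{CLP}.
\end{remark}

\section{Strips and projectors}

\subsection{The building $X$}
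Put $V=k^3$. The vertices of $X$ are the homothety classes of $\oo$-lattices in $V$. Square brackets will denote the homothety class of a chain of lattices. Every edge can be written uniquely as $e=[a\supset b]$ with $a/b$ of length one. The space
$$W_e=b/\pi a$$
has dimension two over $\oo/\pi\oo$. The chambers containing $e$ are given by the lattices $c$ with $b\supsetneq c\supsetneq \pi a$, so they correspond to the lines in $W_e$.

A \emph{pointed chamber} is a chain $t=[a\supset b\supset c]$ with $a\supsetneq b\supsetneq c\supsetneq\pi a$. We call $[a\supset b]$ its \emph{base}, $[b\supset c]$ its \emph{exit edge} and $[c\supset\pi a]$ its \emph{entry edge}. A pointed chamber is determined by the underlying chamber together with any one of these three edges.

The complex $X$ is contractible, and a torsion-free discrete subgroup of $\PGL_3(k)$ acts freely on it.

\subsection{The monoid attached to an edge}
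For $e=[a\supset b]$ set
$$M_e=\{s\in\End(V)\ :\ sa\subseteq a,\ sb\subseteq b,\ s \text{ induces an automorphism of } W_e\}.$$
This is a compact open submonoid of $\End(V)$. Its elements have rank at least two, because this is already true on $a/\pi a$. By a \emph{projector} we mean an idempotent of rank two.

\begin{lemma}\label{projector}
(a) If $s\in M_e$ and $\det s\in\pi\oo$, then $s^{m!}$ converges to a projector in $M_e$ as $m\to\infty$.

(b) A projector $E\in M_e$ induces the identity on $W_e$. Moreover $Ea=Eb$, and the inclusion $Ea\subset b$ induces an isomorphism $Ea/\pi Ea\to W_e$.
\end{lemma}

\begin{proof}
In a finite monoid the powers $s^{m!}$ are eventually equal to an idempotent. Hence $s^{m!}$ converges to an idempotent in the profinite monoid $\End(a)$. The limit lies in $M_e$ and has determinant zero, which gives (a).

In (b), the map induced on $W_e$ is an idempotent automorphism, hence the identity. The module $Ea$ is a direct summand of $a$ of rank two. Its image in $a/\pi a$ is therefore two-dimensional, and it contains the image of $Eb$, which is $W_e$. So the image of $Ea$ equals $W_e$. Thus $Ea\subset b$ and $Ea=E(Ea)\subseteq Eb\subseteq Ea$.
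\end{proof}

For a projector $E$, let $T_E$ be the tree of homothety classes of lattices in the plane $EV$. If $E\in M_e$, we have the vertex
$$o(e,E)=[Ea]\in T_E .$$
By Lemma \ref{projector}(b), its neighbors correspond bijectively to the chambers containing $e$. The chamber $[a\supset b\supset c]$ corresponds to the neighbor $[Ec]$.

\subsection{Strips}
A \emph{successor} of $t=[a\supset b\supset c]$ is a pointed chamber $[c\supset d\supset\pi b]$ with $d\ne\pi a$. Equivalently, it has a different underlying chamber, and its entry edge is the exit edge of $t$. A \emph{strip} is a sequence $t_0,t_1,t_2,\dots$ in which each term is a successor of the previous one. These are the type $1$ galleries of \cite[\S3]{KL2}, traversed backwards. An element $\g\in\PGL_3(k)$ is a \emph{period} of the strip if there is an $n\ge1$ with $t_{i+2n}=\g t_i$ for all $i$.

\begin{proposition}\label{strip}
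Let $\g$ be a period of a strip $t_0,t_1,\dots$, and let $e_i$ be the base of $t_i$. Then $\g$ has a lift $z\in M_{e_0}\cap M_{e_1}$ with $\det z\in\pi\oo$. If $E=\lim z^{m!}$, then $o(e_1,E)$ is the neighbor of $o(e_0,E)$ corresponding to $t_0$.
\end{proposition}

\begin{proof}
Three consecutive terms of a strip have the form
$$[a\supset b\supset c],\qquad [c\supset d\supset\pi b],\qquad [b\supset b'\supset d],$$
with $d\ne \pi a$ and $b'\ne c$. Thus $d+\pi a=c$ and $b'+c=b$. Since $d\subset b'$, we get $b'+\pi a=b$. So the inclusion induces an isomorphism $b'/\pi b\to b/\pi a$.

It follows that there are decreasing sequences of lattices $(a_i)$ and $(c_i)$ with
\begin{equation}\label{sides}
t_{2i}=[a_i\supset a_{i+1}\supset c_i],\qquad t_{2i+1}=[c_i\supset c_{i+1}\supset\pi a_{i+1}],
\end{equation}
such that the inclusions induce isomorphisms $a_{i+1}/\pi a_i\to a_1/\pi a_0$ and $c_{i+1}/\pi c_i\to c_1/\pi c_0$ for all $i$. Choose a lift $z$ of $\g$ with $za_0=a_n$. Then $za_i=a_{n+i}$ and $zc_i=c_{n+i}$ for all $i$. Hence $z\in M_{e_0}\cap M_{e_1}$ and $\ord(\det z)=n$. Finally $o(e_1,E)=[Ec_0]$, which is the neighbor corresponding to $t_0$.
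\end{proof}

The matrix $z$ commutes with $E$ and acts invertibly on the lattice $Ea_0$. Its two eigenvalues on $EV$ are therefore units, and its eigenvalue on $\ker E$ has valuation $n>0$.

\section{Cores}

In this section $H$ is a finitely generated torsion-free discrete subgroup of $\PGL_3(k)$. A \emph{core} for $H$ is a nonempty $H$-invariant set $Y$ of chambers of $X$ with the following properties:
\begin{itemize}
\item $H\backslash Y$ is finite;
\item any two chambers of $Y$ are joined by a sequence of chambers of $Y$ in which consecutive terms share an edge;
\item every edge of a chamber of $Y$ lies in at least two chambers of $Y$.
\end{itemize}
The edges of these chambers are called the edges of $Y$. A core for $H$ is also a core for every subgroup of finite index.

\subsection{Existence of a core}
We use Scott's lemma \cite{Sc}, in the general form due to Delzant; see \cite{Sw}.

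\begin{lemma}[Scott, Delzant]\label{scott}
Let $H$ be a finitely generated, non-cyclic, freely indecomposable group. There is an epimorphism $A\to H$, with $A$ finitely presented, which has the following property. Whenever it factors through an epimorphism $A\to B_1*B_2$, one of $B_1$, $B_2$ has trivial image in $H$.
\end{lemma}

\begin{proposition}\label{core}
If $H$ is non-cyclic and freely indecomposable, then it has a core.
\end{proposition}

\begin{proof}
The quotient $H\backslash X$ is a two-dimensional cell complex made of triangles, with fundamental group $H$. Take $A\to H$ as in Lemma \ref{scott}. Since $A$ is finitely presented, this map factors through $\pi_1(Z)$ for a finite connected subcomplex $Z$. If an edge occurs exactly once as a side of a triangle of $Z$, we collapse that triangle across the edge. This does not change $\pi_1(Z)$. So we may assume that every edge of $Z$ occurs as a side either not at all or at least twice.

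Take the triangles of $Z$ and glue them along edges as in $Z$, making no further identification of vertices. The result is a disjoint union of connected complexes $Z_1,\dots,Z_s$ whose vertex links are connected. The complex $Z$ is obtained from these and a finite graph by identifying vertices. Hence $\pi_1(Z)$ is the free product of the groups $\pi_1(Z_\alpha)$ and a free group.

By the Kurosh theorem, the image of $A$ in $\pi_1(Z)$ is a free product of infinite cyclic groups and of subgroups of conjugates of the $\pi_1(Z_\alpha)$. By Lemma \ref{scott}, only one of these factors has nontrivial image in $H$, so that factor maps onto $H$. As $H$ is not cyclic, $\pi_1(Z_\alpha)\to H$ is surjective for some $\alpha$.

Let $Y$ be the set of chambers lying over the triangles of $Z_\alpha$. The links of $Z_\alpha$ are connected, so loops in $Z_\alpha$ can be pushed off the vertices. Together with the surjectivity, this gives the second property of a core. The third holds because the occurrences of an edge as a side in $Z_\alpha$ correspond bijectively to the chambers of $Y$ containing a given lift of that edge.
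\end{proof}

\subsection{Periodic strips in a core}\label{periodic}
Let $Y$ be a core for $H$. Call a strip \emph{periodic} if all its chambers lie in $Y$ and it has a period in $H$.

\begin{lemma}\label{closing}
If $t_0$ and $t_1$ are pointed chambers of $Y$ and $t_1$ is a successor of $t_0$, then some periodic strip begins with $t_0,t_1$.
\end{lemma}

\begin{proof}
For each edge of $Y$ choose a cyclic permutation of all the chambers of $Y$ containing it. It has no fixed point. Since $H$ acts freely on edges, the choice can be made $H$-equivariantly, and in such a way that the permutation at the exit edge of $t_0$ takes the chamber of $t_0$ to that of $t_1$.

For a pointed chamber $t$ of $Y$, let $\sigma(t)$ be the successor selected by the permutation at the exit edge of $t$. Then $\sigma$ is a bijection of the set of pointed chambers of $Y$, and it commutes with $H$. There are finitely many $H$-orbits, so $\sigma^{2n}(t_0)=\g t_0$ for some $n\ge1$ and $\g\in H$. The strip $(\sigma^i(t_0))_{i\ge0}$ has period $\g$.
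\end{proof}

A \emph{strip projector} is a projector $E=\lim z^{m!}$ obtained by Proposition \ref{strip} from a periodic strip and a period in $H$. We say that $E$ is \emph{attached} to an edge $e$ of $Y$ if $E\in M_e$. By Lemma \ref{closing}, every edge of $Y$ has a strip projector attached to it. Consider the equivalence relation on strip projectors generated by being attached to a common edge. The group $H$ permutes its classes by conjugation.

\begin{lemma}\label{three}
There are at most three equivalence classes.
\end{lemma}

\begin{proof}
Fix a class, and call a chamber of $Y$ good if a member of the class is attached to one of its edges. Let $t$ be good, pointed so that this edge is its base $e$, and let $t'$ be another chamber of $Y$ sharing an edge with $t$. If the shared edge is $e$, then $t'$ is good. Otherwise $t'$ can be pointed so that one of $t,t'$ is a successor of the other. Lemma \ref{closing} and Proposition \ref{strip} then give a strip projector attached both to $e$ and to the base of $t'$. So $t'$ is good again.

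Hence all chambers of $Y$ are good, for every class. A chamber has three edges, and the strip projectors attached to one edge lie in one class.
\end{proof}

\subsection{Groups which are not Zariski dense}

\begin{proposition}\label{reducible}
If $H$ has a core and is not Zariski dense in $\PGL_3$, then a subgroup of finite index in $H$ is isomorphic to $F_n\times\Z$ for some $n \ge 0$.
\end{proposition}

\begin{proof}
Pass to a subgroup of finite index whose Zariski closure is connected. Let $z$ and $E$ come from a periodic strip. Suppose that $H$ fixes no point and no line of $\PP^2(k)$. The commutant of its preimage in $\GL_3(k)$ is then a division algebra which preserves the line $\ker E$, so it equals $k$, and $H$ is absolutely irreducible. The only proper connected irreducible subgroup of $\PGL_3$ over $\bar k$ is ${\rm SO}_3$, up to conjugacy. Its elements have eigenvalues proportional to $\lambda,1,\lambda^{-1}$, and those of $z$ are not of this form. So $H$ fixes a point or a line. Duality of lattices is an automorphism of $X$ which takes cores to cores. We may therefore assume that $H$ preserves a one-dimensional subspace $x\subset V$.

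Call an edge $[a\supset b]$ \emph{marked} if $a\cap x\ne b\cap x$. Every chamber has exactly one marked edge, and we point the chamber so that this edge is its base. An unmarked edge $[b\supset c]$ is the exit edge of at most one chamber $[a\supset b\supset c]$ pointed in this way, since necessarily $a=b+\pi^{-1}(b\cap x)$.

Let $N=|H\backslash Y|$. The exit edges of the chambers of $Y$ form $N$ orbits of unmarked edges. There are $2N$ orbits of incident pairs consisting of a chamber of $Y$ and an unmarked edge, and every edge of $Y$ lies in at least two chambers. Hence every unmarked edge of $Y$ lies in exactly two chambers of $Y$, as the exit edge of one and the entry edge of the other. Thus each chamber of $Y$ begins a unique strip in $Y$. All bases of this strip are marked, and it is periodic by Lemma \ref{closing}. Let $P\subset H$ be the set of periods of these strips.

Take such a strip, with the notation \eqref{sides}, and let $z$ be the lift of a period with $za_0=a_n$. Since the bases are marked, $a_n\cap x=\pi^n(a_0\cap x)$. Comparing lengths gives $a_0=a_n+(a_0\cap x)$. Therefore
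$$z^{-j}a_0=a_0+\pi^{-nj}(a_0\cap x)\qquad (j\ge0).$$
The right side depends only on $a_0$ and $nj$, and $H$ acts freely on vertices. So if two of our strips begin with the same base, then any period of one and any period of the other have a common positive power. Also, a period of the strip beginning at $t$ is a period of the strip beginning at the successor of $t$. Since $Y$ is connected, any two elements of $P$ have a common positive power.

The set $P$ is invariant under conjugation. Hence for $\g\in P$ and $h\in H$ we have $h\g^ih^{-1}=\g^j$ for some $i,j>0$, and the absolute values of the eigenvalues force $i=j$. As $H$ is finitely generated, some power $\delta\neq 1$ of $\g$ is central in $H$. Then $H$ preserves the image and the kernel of the projector belonging to $\g$. The stabilizer of these two subspaces in $\PGL_3(k)$ is isomorphic to $\GL_2(k)$, and we regard $H$ as a discrete subgroup of the latter.

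If $\delta$ is not scalar in $\GL_2(k)$, then $H$ lies in the unit group of the quadratic algebra $k[\delta]$, so $H$ is $\Z$ or $\Z^2$. If $\delta$ is scalar, then $H\cap k^\times$ is infinite cyclic and cocompact in $k^\times$. The image of $H$ in $\PGL_2(k)$ is then discrete and finitely generated. By Selberg's lemma and Ihara's theorem it has a free subgroup $F_n$ of finite index, whose preimage in $H$ is $F_n\times\Z$.
\end{proof}

\section{The group attached to a strip projector}

We keep the notation of \S\ref{periodic}. Let $\tilde H$ be the preimage of $H$ in $\GL_3(k)$, and let $\cS$ be the closure of $\tilde H$ in $\End(V)$. This is a closed monoid which contains the scalars and all strip projectors.

\subsection{Arrows}
Let $E,E'\in\cS$ be projectors. An \emph{arrow} from $E'$ to $E$ is an element $s\in E\cS E'$ for which there is an $s'\in E'\cS E$ with $ss'=E$ and $s's=E'$. Arrows can be composed and inverted, and an arrow induces an isomorphism of trees $T_{E'}\to T_E$. For example, if $g\in \tilde H$, then $gE'$ is an arrow from $E'$ to $gE'g^{-1}$.

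The arrows from $E$ to itself form a closed subgroup $G_E$ of $\GL(EV)$ which contains the scalars. Its image $\bar G_E$ in $\PGL(EV)\cong\PGL_2(k)$ is closed too. The compactness of $M_e$ supplies many arrows.

\begin{lemma}\label{arrows}
Let $E,E'\in \cS\cap M_e$ be projectors.

(a) For every $s\in\cS\cap M_e$ we have $EsE\in G_E$, and this element fixes $o(e,E)$.

(b) $EE'$ is an arrow from $E'$ to $E$. It takes $o(e,E')$ to $o(e,E)$, and it respects the labelling of the neighbors of these vertices by the chambers containing $e$.
\end{lemma}

\begin{proof}
By Lemma \ref{projector}(a), $(EsE)^{m!}$ converges to a projector in $E\cS E$, which can only be $E$. Any limit point of $(EsE)^{m!-1}$ is then an inverse of $EsE$ in $E\cS E$. Both elements preserve $Ea$, where $e=[a\supset b]$. This proves (a).

Let $u$ be the inverse of $EE'E$ in $G_E$. Then $E'u\in E'\cS E$ is a right inverse of $EE':E'V\to EV$. It is a two-sided inverse because the two spaces have the same dimension. By Lemma \ref{projector}(b), $E$ maps $E'a$ into $Ea$ and induces the identity of $W_e$ modulo $\pi$. This gives the rest of (b).
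\end{proof}

\subsection{The group $\bar G_E$ is unbounded}

\begin{proposition}\label{unbounded}
For every strip projector $E$, the group $\bar G_E$ is not compact.
\end{proposition}

\begin{proof}
Let $\Omega\subset T_E$ be the set of vertices $s\cdot o(e',E')$, where $e'$ is an edge of $Y$, $E'$ is a strip projector attached to $e'$, and $s$ is an arrow from $E'$ to $E$. It is nonempty and $G_E$-invariant.

Suppose that $(e',E',s)$ and $(e'',E'',s'')$ are two such triples, with $e''=ge'$ for some $g\in\tilde H$. Both $gE'g^{-1}$ and $E''$ lie in $M_{e''}$. By Lemma \ref{arrows}(b), $u=E''gE'$ is an arrow from $E'$ to $E''$ which takes $o(e',E')$ to $o(e'',E'')$. Hence $s''us^{-1}\in G_E$ takes the first vertex of $\Omega$ to the second. Since $Y$ has finitely many orbits of edges, $\Omega$ is a finite union of $G_E$-orbits.

Next let $v=s\cdot o(e',E')\in\Omega$, and let $t$ be a chamber of $Y$ containing $e'$, pointed with base $e'$. Take a periodic strip beginning with $t$. Let $E_t$ be its projector and $e_1$ the base of its second term. By Proposition \ref{strip} and Lemma \ref{arrows}(b), the vertex $sE'E_t\cdot o(e_1,E_t)\in \Omega$ is the image under $s$ of the neighbor of $o(e',E')$ labelled by $t$. There are at least two choices of $t$, so $v$ has at least two neighbors in $\Omega$.

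A nonempty finite set of vertices of a tree cannot have this property. Hence $\Omega$ is infinite, and $G_E$ has an infinite orbit in $T_E$.
\end{proof}

\subsection{The group $\bar G_E$ is open}
Say that a subset of the $k$-points of an algebraic group is \emph{$\Q_p$-dense} if it is Zariski dense in the restriction of scalars of that group from $k$ to $\Q_p$. We shall use the theorem of Tits that an open noncompact subgroup of $\PGL_2(k)$ contains $\PSL_2(k)$; see \cite{Pr}.

\begin{thm}\label{levi}
If $H$ has a core and is $\Q_p$-dense in $\PGL_3$, then $G_E\supseteq \SL(EV)$ for every strip projector $E$.
\end{thm}

\begin{proof}
Put $\bG=\Res_{k/\Q_p}\PGL_3$. This group is connected and has no proper nontrivial normal $\Q_p$-subgroup.

Let $E=\lim z^{m!}$ be a strip projector, and let $a$ be a lattice with $Ea\subseteq a$. For $j\ge1$ set
$$\Sigma_j(E)=\tilde H\cap\big(E+\pi^j\End(a)\big).$$
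This is a semigroup, and it contains $z^{m!}$ for large $m$. The Zariski closure of its image in $\bG$ is a closed subsemigroup, hence a nontrivial algebraic $\Q_p$-subgroup. These subgroups decrease with $j$, so they are eventually equal to one group $\bL_E$. The sets $E+\pi^j\End(a)$ form a basis of neighborhoods of $E$. Thus $\bL_E$ is independent of $a$, and $\bL_{gEg^{-1}}=g\bL_Eg^{-1}$ for $g\in\tilde H$.

We claim that $\bL_E$ depends only on the equivalence class of $E$. Let $E'=\lim z'^{\,m!}$ be attached to the same edge as $E$, and let $s'$ be the inverse of the arrow $EE'$. Then $E\cdot E'\cdot s'=E$. Fix $j$ so large that the image of $\Sigma_j(E)$ lies in $\bL_E$. By continuity of multiplication, if $m$ and $j'$ are large and $g\in\tilde H$ is close to $s'$, then
$$z^{m!}\,\Sigma_{j'}(E')\,g\subseteq\Sigma_j(E).$$
Take Zariski closures. Since $z^{m!}\in\bL_E$, we get $\bL_{E'}g\subseteq\bL_E$. Hence $g\in\bL_E$ and $\bL_{E'}\subseteq\bL_E$. The claim follows by symmetry.

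By Lemma \ref{three}, a subgroup of finite index in $H$ normalizes $\bL_E$. This subgroup is Zariski dense in $\bG$. So $\bL_E$ is normal, and therefore $\bL_E=\bG$.

Let $E$ be attached to $e$. As $M_e$ is open, $\Sigma_j(E)\subset M_e$ for large $j$. By Lemma \ref{arrows}(a), the image of $E\Sigma_j(E)E$ lies in a compact subgroup of $\bar G_E$. The map $g\mapsto EgE|_{EV}$ is a dominant rational map from $\PGL_3$ to $\PGL_2$, so this image is $\Q_p$-dense in $\PGL_2$. Consequently $\bar G_E$ is closed, $\Q_p$-dense and not discrete. As a closed subgroup of a $p$-adic Lie group it has a Lie algebra, which is then a nonzero ideal of the simple $\Q_p$-Lie algebra $\fsl_2(k)$. Thus $\bar G_E$ is open. Proposition \ref{unbounded} and the theorem of Tits complete the proof.
\end{proof}

\section{Proofs of Theorems \ref{structure} and \ref{classification}}

\subsection{Minimality}

\begin{proposition}\label{minimal}
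If $H$ has a core and is $\Q_p$-dense in $\PGL_3$, then $H$ acts minimally on $\mathcal F(k)$.
\end{proposition}

\begin{proof}
Fix a strip projector $E$. Let $L$ be the line of $\PP^2(k)$ given by $EV$, and $x_0$ the point given by $\ker E$. We use the following observation repeatedly. If $g_j\in\tilde H$ converges to $s\in\cS$, and $s$ is injective on a subspace $U\subset V$, then $g_jU$ converges to $sU$. The same holds for the transposes acting on $V^*$.

Let $\Lambda$ be a nonempty closed invariant set of points. As $H$ does not fix $x_0$, there is an $x\ne x_0$ in $\Lambda$. Then $\Lambda$ contains $G_E\cdot Ex$, which is all of $L$ by Theorem \ref{levi}. Dually, a nonempty closed invariant set of lines contains every line through $x_0$. Apply this to the set of lines contained in $\Lambda$. It follows that $\Lambda=\PP^2(k)$. So $H$ acts minimally on points and, by the dual argument, on lines.

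Now let $\Phi$ be a nonempty closed invariant set of flags. It contains a flag $(x,\ell)$ with $x_0\notin\ell$. Applying $E$ shows that $(Ex,L)\in\Phi$, and applying $G_E$ shows that every flag with line $L$ belongs to $\Phi$. The lines all of whose flags belong to $\Phi$ form a nonempty closed invariant set. Hence every line has this property, and $\Phi=\mathcal F(k)$.
\end{proof}

\subsection{A proof of Theorem \ref{structure}}
We first record a standard fact.

\begin{lemma}\label{goursat}
A Zariski dense subgroup $H$ of $\PGL_3(k)$ is $\Q_p$-dense if the numbers $\Tr\,\Ad(h)$, $h\in H$, generate $k$ over $\Q_p$.
\end{lemma}

\begin{proof}
Over $\bar\Q_p$ the restriction of scalars is a product of copies of $\PGL_3$, indexed by the embeddings of $k$. The closure of $H$ maps onto each factor. If it were a proper subgroup, Goursat's lemma would show that its projection to some pair of factors is the graph of an isomorphism. The two corresponding embeddings would then agree on all the traces.
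\end{proof}

By Grushko's theorem, $\G$ is a free product of finitely many finitely generated groups, each infinite cyclic or else non-cyclic and freely indecomposable. The cyclic factors satisfy (1). Let $H$ be one of the others. It has a core by Proposition \ref{core}. If it is not Zariski dense, it satisfies (1) by Proposition \ref{reducible}.

Suppose that $H$ is Zariski dense, and let $K$ be the field generated over $\Q_p$ by the numbers $\Tr\,\Ad(h)$. A theorem of Vinberg \cite{Vi} says that a Zariski dense subgroup of an adjoint simple group in characteristic zero consists of $K$-points of a $K$-form of that group, whenever $K$ contains its adjoint traces. So $H\subset\bG_0(K)$ for a $K$-form $\bG_0$ of $\PGL_3$. If $\bG_0$ had $K$-rank at most one, then $\bG_0(K)$ would be compact or would act properly on a tree, and $H$ would be free. Hence $\bG_0$ is split.

Every $k$-automorphism of $\PGL_3$ is inner or is the composite of an inner automorphism with the transpose inverse, and the latter preserves $\PGL_3(K)$. So a conjugate of $H$ lies in $\PGL_3(K)$. Now replace $k$ by $K$. By Proposition \ref{core}, this conjugate has a core in the building over $K$, and by Lemma \ref{goursat} it is $\Q_p$-dense. Proposition \ref{minimal} gives (2). \qed

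\subsection{A proof of Theorem \ref{classification}}
A group as in (2) is discrete, and the orbit of a point of the open set is not dense. So (2) implies (1).

Assume (1). By Selberg's lemma we may take $\G$ to be a torsion-free discrete subgroup which does not act minimally. No subgroup of $\G$ acts minimally either. By Theorem \ref{structure}, $\G=H_1*\cdots*H_r$, where each $H_i$ is virtually a product $F_n\times\Z$. Subgroups of finite index in such a product have the same form, so $H_i$ has a normal subgroup $N_i$ of finite index of this form. By the Kurosh theorem, the kernel of $\G\to\prod H_i/N_i$ is a free product of finitely many conjugates of the $N_i$ and infinite cyclic groups. This proves (3).

Every free product in (3) embeds in $(F_2\times\Z)*\Z$. To show that (3) implies (2), it suffices to treat this group. The construction works over any $k$. We use the maximum norm on $k^2$ and $k^3$.

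Put $\xi_1=0$, $\xi_{-1}=1$, $\xi_2=\pi^2$, $\xi_{-2}=1+\pi^2$ and $u_i=(1,\xi_i)$. For $i=\pm1,\pm2$ define $f_i\in\GL_2(k)$ by $f_iu_i=\pi^{-4}u_i$ and $f_iu_{-i}=\pi^4u_{-i}$, so that $f_{-i}=f_i^{-1}$. Consider the disjoint sets
$$C_i=\{\lambda(1,y):\ \ord\,\lambda \text{ even},\ y\equiv\xi_i \bmod \pi^3\},\qquad
C_0=\{\lambda(y,1):\ \ord\,\lambda\text{ even},\ y\in\pi^2\oo\}.$$
Let $v\in C_j$ have norm one, where $j\ne-i$ and $j=0$ is allowed. Then $v=\alpha u_i+\alpha'u_{-i}$ with $\ord\,\alpha\in\{0,2\}$ and $\alpha'\in\oo$. Hence $f_iv=\pi^{-4}\alpha(u_i+\pi^8\alpha'\alpha^{-1}u_{-i})$ lies in $C_i$. Thus $f_iC_j\subseteq C_i$.

Let $F_2\times\Z$ act on $k^2$ through $f_1$, $f_2$ and the scalar $\pi^4$. Put
$$\varphi(v)=\pi^{-1}v_1+v_2,\qquad D=\{v\in k^2:\ v\equiv(0,1)\bmod\pi^2\}\subset C_0 .$$
On all five sets $C_j$ we have $|\varphi(v)|\ge\|v\|$. If $g\neq1$ and $v\in D$, then $\ord\,\varphi(gv)$ is odd or is a nonzero multiple of $4$. Therefore
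\begin{equation}\label{far}
|\varphi(gv)-1|=\max(|\varphi(gv)|,1)\ge\|(gv,1)\|.
\end{equation}

Embed $k^2$ in $\PP^2(k)$ by $v\mapsto[v,1]$, and define the continuous function $\delta([v,w])=|\varphi(v)-w|/\|(v,w)\|$. Its zero set is a line $\ell$ through $(0,1)$. We have $\delta\le|\pi|$ on $D$, while $\delta\ge1$ on $gD$ for $g\ne1$ by \eqref{far}. Set
$$D'=D\cap\{\delta<|\pi|\},\qquad B=\{\delta\ge|\pi|\},\qquad O=D\cap B .$$
The set $O$ is open and contains $(\pi^2,1)$. The set $B$ is compact and does not meet $\ell$.

Choose flags $(x_+,\ell_+)$ and $(x_-,\ell_-)$ with $x_+\notin\ell_-$ and $x_-\notin\ell_+$, both so close to $((0,1),\ell)$ that $x_\pm\in D'$ and $\ell_\pm\cap B=\emptyset$. Let $h$ have eigenlines $x_+$, $\ell_+\cap\ell_-$, $x_-$ with eigenvalues $\pi^{-N},1,\pi^N$. For $N$ large, $h^nB\subseteq D'$ for all $n\ne0$. By induction on its length, every nontrivial reduced word in $(F_2\times\Z)*\langle h\rangle$ maps $O$ into $D'$ or into $\{\delta\ge1\}$. Both sets are disjoint from $O$. This proves (2). \qed

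\section{A proof of Theorem \ref{surface}}

Let $\rho_\theta:\G\to\SL_3(k)$ be an analytic family of representations of a finitely generated group, defined for $\theta$ near $0$ in $k^n$. Differentiation gives a linear map $k^n\to H^1(\G,\fsl_3(k))$. We call the family \emph{effective} if this map is injective. If $f$ is an analytic germ at $0\in k^n$ with values in a group $G$ with Lie algebra $\mathfrak g$, its \emph{jet} is the pair $j(f)=(f(0),(df\cdot f^{-1})(0))$ in $G\ltimes\Hom(k^n,\mathfrak g)$. The map $j$ is multiplicative.

\subsection{Density of jets}

\begin{lemma}\label{jets}
Let $\rho_\theta$ be effective. If $\rho_0(\G)$ is Zariski dense in $\SL_3$, then the jets of the germs $\rho_\theta(\g)$ are Zariski dense in $\SL_3\ltimes\Hom(k^n,\fsl_3)$. The same holds with ``$\Q_p$-dense'' in place of ``Zariski dense''.
\end{lemma}

\begin{proof}
In either case the closure of the group of jets maps onto $\SL_3$. It meets $\Hom(k^n,\fsl_3(k))$ in a $\Q_p$-subspace invariant under ${\rm ad}\,\fsl_3(k)$. These operators generate $\End_k(\fsl_3(k))$ as a $\Q_p$-algebra. So the intersection consists of all maps vanishing on some $k$-subspace $T\subseteq k^n$. If $0\ne\tau\in T$, the cocycle obtained by differentiating in the direction $\tau$ extends to an algebraic cocycle of $\SL_3$, or of its restriction of scalars. These groups are reductive, so the cocycle is a coboundary. This contradicts effectiveness. Hence $T=0$.
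\end{proof}

\subsection{Instability}

\begin{thm}\label{instability}
Let $\G$ be finitely generated, torsion-free, non-cyclic and freely indecomposable. Let $\rho_\theta$, $\theta\in k^4$, be an effective family such that $\rho_0$ is injective, with image discrete and $\Q_p$-dense in $\SL_3$. Then there are $\theta$ arbitrarily close to $0$ for which $\rho_\theta$ is not injective.
\end{thm}

\begin{proof}
The image $H$ of $\rho_0(\G)$ in $\PGL_3(k)$ is discrete and isomorphic to $\G$. Take a core and a strip projector $E=\lim z^{m!}$, and write $z=\kappa\rho_0(\zeta)$ with $\kappa\in k^\times$ and $\zeta\in\G$. Choose a basis in which $E=\diag(1,1,0)$ and the upper left block of $z$ lies in $\GL_2(\oo)$. The eigenvalue of $z$ on $\ker E$ is simple. After conjugating by an analytic family of matrices, we may therefore assume that $z_\theta=\kappa\rho_\theta(\zeta)$ is block diagonal for all $\theta$. Write
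$$\rho_\theta(\g)=\begin{pmatrix}\beta_\g&c_\g\\ r_\g&*\end{pmatrix},$$
where $\beta_\g$ is a germ of $2\times2$ matrices. Let $\cA$ be the semigroup of germs generated by $k^\times$ and by those $\beta_\g$ for which $\beta_\g(0)$ is invertible. The set $E\tilde HE$ is dense in $E\cS E$. So by Theorem \ref{levi},
\begin{equation}\label{values}
\text{the closure of }\{f(0):f\in\cA\}\text{ contains }k^\times\SL_2(k).
\end{equation}

\smallskip
\noindent\emph{Step 1. The closure $J$ of the jets of $\cA$ in $\PGL_2(k)\ltimes\Hom(k^4,\fsl_2(k))$ is an open subgroup.}

Let $f\in\cA$. Since $f(0)^2\in k^\times\SL_2(k)$, there is by \eqref{values} an $f'\in\cA$ with $(f'f^2)(0)\in\GL_2(\oo)$. The jet of $f'f^2$ lies in a compact subgroup, so its inverse is a limit of its positive powers. Hence $j(f)^{-1}\in J$, and $J$ is a closed subgroup.

Taking the upper left block is a dominant rational map on jets, so $J$ is $\Q_p$-dense by Lemma \ref{jets}. Its Lie algebra is therefore an ideal. By \eqref{values}, $J$ contains a jet whose value has infinite order in $\PGL_2(\oo)$, so this ideal has nonzero projection to $\fsl_2(k)$. It then projects onto $\fsl_2(k)$. Taking brackets shows that it contains $\Hom(k^4,\fsl_2(k))$ as well. Thus $J$ is open.

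\smallskip
\noindent\emph{Step 2. A system of four equations.}

Let $C\subset J$ be a compact open pro-$p$ subgroup whose image $C_0$ in $\PGL_2(k)$ lies in $\PGL_2(\oo)$. Its Frattini subgroup is open. Hence $C$ is topologically generated by the jets of finitely many $f_1,\dots,f_r\in\cA$, and we may take $f_i(0)\in\GL_2(\oo)$. As $C$ is compact, the jets of the positive words in $f_1,\dots,f_r$ are dense in $C$.

By Zariski density there is an $x\in\G$ with $\beta_x(0)$ invertible, $r_x(0)\ne0$ and $c_x(0)\ne0$. The set of $g\in\GL_2(k)$ such that $r_x(0)\,g\,u\,c_x(0)=0$ for some $u\in C_0$ is open and meets $\SL_2(k)$. By \eqref{values} there are $f_0\in\cA$ and $u\in C_0$ with
$$r_x(0)\,f_0(0)\,u\,c_x(0)=0 .$$

Let $\oo\langle\theta\rangle$ be the ring of power series over $\oo$ whose coefficients tend to zero, and put $k\langle\theta\rangle=k\otimes_\oo\oo\langle\theta\rangle$. After rescaling $\theta$ we may assume that
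\begin{itemize}
\item all entries of all $\rho_\theta(\g)$ lie in $k\langle\theta\rangle$;
\item $f_1,\dots,f_r\in\GL_2(\oo\langle\theta\rangle)$ and $f_0,\beta_x\in\GL_2(k\langle\theta\rangle)$;
\item $z_\theta\equiv z$ modulo $\pi\oo\langle\theta\rangle$.
\end{itemize}
For positive words $A,B$ in $f_1,\dots,f_r$ put
$$\Psi=\big(A_{12},\ A_{21},\ A_{11}-A_{22},\ \pi^N r_xf_0Bc_x\big).$$
Here $N$ is independent of $A$ and $B$, and is chosen so that $\Psi$ has integral coefficients.

If $A$ and $B$ had the projective jets $(1,D_1)$ and $(u,D_2)$, then $\Psi(0)$ would vanish. The group $C$ contains these jets for all $D_1$, $D_2$ in certain nonempty open sets. Choose $D_1$ of rank three. Then choose $D_2$ so that the differential of the last component of $\Psi$ would be nonzero on $\ker D_1$. This is possible because $r_x(0)f_0(0)\,\xi\,u\,c_x(0)$ is a nonzero linear form in $\xi\in\fsl_2(k)$. For these jets $d\Psi(0)$ would be invertible.

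Approximating the two jets, we obtain words $A,B$ for which $\Psi(0)$ is arbitrarily small while $|\det d\Psi(0)|$ stays bounded below. When $\|\Psi(0)\|<|\det d\Psi(0)|^2$, Hensel's lemma gives a zero $\theta_*$ of $\Psi$ with $d\Psi(\theta_*)$ invertible and $\|\theta_*\|\le\|\Psi(0)\|/|\det d\Psi(0)|$. Fix $A$, $B$ and such a zero, as close to $0$ as we please.

\smallskip
\noindent\emph{Step 3. Passing to elements of $\G$.}

The congruence $z_\theta\equiv z$ implies that $z_\theta^{m!}\to E$ in the Gauss norm. Write $A=\lambda\beta_{\g_1}\cdots\beta_{\g_s}$ with $\lambda\in k^\times$. Then
$$w_m=\lambda\, z_\theta^{m!}\rho_\theta(\g_1)z_\theta^{m!}\cdots\rho_\theta(\g_s)z_\theta^{m!}\ \longrightarrow\ \diag(A,0).$$
In the same way we find $v_m\to\rho_\theta(x)\,\diag(f_0B,0)\,\rho_\theta(x)$. Each of $w_m$ and $v_m$ is a constant multiple of the image under $\rho_\theta$ of an element of $\G$. The limit of $v_m$ has $(3,3)$-entry $r_xf_0Bc_x$, and its upper left block is the invertible matrix $\beta_xf_0B\beta_x$.

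The eigenvalue $0$ of $\diag(A(\theta_*),0)$ is simple. For $w$ near this matrix, let $E_w$ be the spectral projector belonging to the other two eigenvalues, and put $Q(w)=E_wE+(1-E_w)(1-E)$. Then $Q$ is analytic, $Q(w)^{-1}wQ(w)$ is block diagonal, and $Q(w)=1$ if $w$ is block diagonal. Set
$$w_m'=Q(w_m)^{-1}w_mQ(w_m),\qquad v_m'=Q(w_m)^{-1}v_mQ(w_m).$$
Define $\Psi_m$ in the same way as $\Psi$, using the upper left block of $w'_m$ in place of $A$ and the $(3,3)$-entry of $v'_m$ in place of $r_xf_0Bc_x$. On a small ball around $\theta_*$, the power series $\Psi_m$ converge to $\Psi$. By Hensel's lemma, $\Psi_m$ has a zero $\theta_m$ for large $m$, with $\theta_m\to\theta_*$.

\smallskip
\noindent\emph{Step 4. The representation $\rho_{\theta_m}$ is not injective for large $m$.}

Put $w=w'_m(\theta_m)$ and $v=v'_m(\theta_m)$. Then $w=\diag(\mu,\mu,\nu)$ with $0<|\nu|<|\mu|$, and $v_{33}=0$. The upper left block of $v$ is invertible, so $(v^{-1})_{33}\ne0$. In terms of the third basis vector $\varepsilon$, this says that $v\varepsilon\in EV$ and $\varepsilon\notin vEV$.

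Both $w$ and $vwv^{-1}$ preserve the flag $k\,v\varepsilon\subset k\,v\varepsilon+k\varepsilon$, so they generate a solvable group. Suppose that $w^j$ commutes with $vw^jv^{-1}$ for some $j\ne0$. Then $\varepsilon$ is an eigenvector of $vw^jv^{-1}$, so it lies in $vEV$ or in $k\,v\varepsilon$. Both are false. Therefore $\rho_{\theta_m}(\G)$ has a solvable subgroup which is not virtually abelian.

On the other hand, $\rho_0(\G)$ has no nontrivial unipotent element, since such an element generates an infinite relatively compact group. By the Lie--Kolchin theorem, every solvable subgroup of $\G\cong\rho_0(\G)$ is then virtually abelian. So $\rho_{\theta_m}$ is not injective.
\end{proof}

\subsection{Surface groups}
The group $S$ is torsion-free. So a representation is injective with discrete image exactly when no nontrivial element of $S$ is sent into the open subgroup $\SL_3(\oo)$. This is a closed condition. Suppose that it holds on a nonempty open set $U$.

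The group $S$ is freely indecomposable and is not virtually of the form $F_n\times\Z$. By Propositions \ref{core} and \ref{reducible}, every $\rho\in U$ has Zariski dense image. Hence $H^0(S,\fsl_3(k))=0$, and $H^2(S,\fsl_3(k))=0$ by Poincar\'e duality. The latter means that the map $\SL_3(k)^{2g}\to\SL_3(k)$ given by the surface relator is a submersion at $\rho$. So $U$ is an analytic manifold, and its tangent space at $\rho$ is the space of cocycles. As $\dim H^1(S,\fsl_3(k))=16(g-1)\ge4$, every point of $U$ is the center of an effective four-parameter family in $U$.

By the first part of Lemma \ref{jets}, on such a family some function $\Tr\,\Ad\,\rho_\theta(\g)$ has nonzero differential at $0$. Its values fill an open subset of $k$, so one of them lies in none of the finitely many proper subfields of $k$ containing $\Q_p$. By Lemma \ref{goursat}, the corresponding representation has $\Q_p$-dense image in $\PGL_3$, hence also in $\SL_3$. Theorem \ref{instability}, applied to an effective family centered at this representation, gives a non-injective element of $U$. This contradiction proves Theorem \ref{surface}. \qed

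\end{document}
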